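\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\bR}{\mathbf R}
\newcommand{\bG}{\mathbf G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\lb}{\underline{\ell}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rad}{Rad}
\def\<{\langle}
\def\>{\rangle}

\title{Existence of black holes due to condensation of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Schoen and Yau \cite{SY83} proved that an initial data set has an apparent horizon once its matter satisfies $\mu-|J|\ge\Lambda$ on a region whose radius exceeds a multiple of $\Lambda^{-1/2}$. Yau \cite{Y} showed that the mean curvature of the boundary also contributes to $\Lambda$. Higher dimensions and other notions of size are treated in \cite{HKKZ}. The gravitational field inside the region contributes nothing to these criteria. In vacuum only Yau's boundary term is left; see \cite{DMY} for a recent use of it. The other vacuum results known to us concern special families of data, such as the critical sequences of \cite{BOM} and the pulses of \cite{C,KLR,AL}. We prove a general criterion in which spacetime curvature takes the place of matter.

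Let $\varrho$ be the largest absolute value of an eigenvalue of the curvature operator of spacetime. It is a scalar invariant, and $|R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}|\le24\varrho^2$. It vanishes for a single plane wave, just as $\mu-|J|$ vanishes for a single beam of light. Suppose that the curvature has size $A$ and varies on a length scale $\lambda$. We show that \emph{if $\varrho\ge\sigma A$ on a region of radius at least $C(\sigma)/(A\lambda)$, and no white hole is present, then there is an outer trapped surface at time $\lambda$.} The region may be pure vacuum. No symmetry and no boundary condition is assumed, and the field may be weak or strong. Gravitational waves of this size have effective energy density of order $A^2\lambda^2$ \cite{I}. So the theorem is the criterion of Schoen and Yau with gravitational energy as the source, and an example shows that the order of the radius is optimal. The precise statement is Theorem \ref{main}.

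The proof has two new steps. The scalar curvature identity for Jang's equation contains squares that are usually discarded. We show that, up to a divergence, they dominate certain components of the spacetime curvature. These components can vanish along a wave front at an instant when its shear is zero. We therefore add a circle to spacetime and solve Jang's equation on a slice whose time coordinate oscillates around the circle. On that slice the controlled components detect every curvature operator that is not nilpotent. Squares in Witten's identity were used to bound curvature in \cite{BF}, and related rigidity for stable marginally trapped surfaces appears in \cite{Ca}.

\section{Existence of graphs with small null expansion}

For a spacelike hypersurface with future unit normal $n$ we write $k(X,Y)=\<D_Xn,Y\>$. A compact domain $K$ in a three dimensional slice is \emph{future outer trapped} if $\pa K$ is smooth and nonempty and $H+\tr_{\pa K}k<0$, where $H$ is the mean curvature for the outward normal. It is \emph{past outer trapped} if $H-\tr_{\pa K}k<0$.

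For a function $f$ on an initial data set $(N,g,k)$, put $W=(1+|\na f|^2)^{1/2}$ and
\[
\theta_k[f]=\Big(g^{ij}-\frac{f^if^j}{W^2}\Big)\Big(k_{ij}-\frac{\na_i\na_jf}{W}\Big).
\]
This is the null expansion of the graph of $f$ in $N\times\mathbb R$ for the upward normal. Note that $\theta_{-k}[-f]=-\theta_k[f]$. We use two standard facts about Jang's equation on a closed manifold $N$.

\medskip
\noindent(J1) \emph{In any dimension, if $c$ is a smooth positive function, then $\theta_k[f]=-cf$ has a smooth solution.}

\smallskip
This is the continuity argument of \cite[\S4]{SY81}, where $c$ is constant. The maximum principle bounds $|f|$. Differentiating the equation along $\na f$ at a maximum of $|\na f|$ gives $c|\na f|^2\le(C+|f||\na c|)|\na f|$. Higher estimates follow from quasilinear elliptic theory, and the linearization is invertible because $c>0$.

\medskip
\noindent(J2) \emph{Let $\dim N=3$ and $\theta_k[f_\e]=-\e f_\e$. Suppose that $\max f_\e\to\infty$ along a sequence $\e\to0$. Then, along a subsequence, $f_\e\to+\infty$ on a nonempty open set $N_+$ whose boundary is a smooth embedded surface with $H+\tr_{\pa N_+}k=0$ for the outward normal.}

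\smallskip
This is the interior blow-up analysis of \cite[Proposition 4]{SY81}, in the form given in \cite{AM,E,AEM}. The set $N_+$ is nonempty because the graphs have uniformly bounded curvature and are horizontal at their highest points.

\medskip
The first lemma is the hemisphere barrier of Concus and Finn \cite{CF}.

\begin{lemma}\label{cap}
Let $(N,g)$ be closed and let $r$ be less than its injectivity radius. There is $C=C(g,r)$ such that, for all $k$, all smooth $f$ and all $x\in N$, some $p\in B_r(x)$ satisfies
\[
f(p)\ge f(x),\qquad \theta_k[f](p)\ge\big(g^{ij}-W^{-2}f^if^j\big)k_{ij}(p)-C.
\]
\end{lemma}

\begin{proof}
Let $d_x$ be the distance from $x$ and let $b=-(r^2-d_x^2)^{1/2}$. The mean curvature of the graph of $b$ is, up to sign, $\Delta d_x^2/2r$, which is bounded. Since $b$ has infinite slope on $\pa B_r(x)$, the function $f-b$ attains its maximum at an interior point $p$. There $\na f=\na b$ and $\na^2f\le\na^2b$. Also $f(p)-f(x)\ge b(p)-b(x)\ge0$.
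\end{proof}

\begin{lemma}\label{super}
Let $(S,g,k)$ be a compact three dimensional initial data set, each component of which has boundary. Suppose that its interior contains no future outer trapped domain. Then for every compact set $S'$ in the interior and every $\delta>0$, there is a smooth function $F$ with $\theta_k[F]\ge-\delta$ on $S'$.
\end{lemma}

\begin{proof}
Extend $g$ and $k$ smoothly to the double $N$ of $S$. Choose a compact neighborhood $S''$ of $S'$ and a small $r$ such that the $2r$-neighborhood of $S''$ lies in the interior of $S$. Choose a smooth function $h\ge\delta/6$ which equals $\delta/6$ on $S'$ and satisfies $2h\ge C(g,r)+3|k|$ outside $S''$. Solve $\theta_{k+hg}[f_\e]=-\e f_\e$ on $N$.

The trace of $g$ on a graph lies between $2$ and $3$. So Lemma \ref{cap} gives $f_\e\le0$ at all points at distance at least $r$ from $S''$. If $\max f_\e$ were unbounded as $\e\to0$, then (J2) would give a domain in the interior of $S$ whose boundary satisfies $H+\tr k=-2h<0$. Hence $\max f_\e$ stays bounded. For small $\e$, the function $F=f_\e$ satisfies $\theta_k[F]\ge-\e F-3h\ge-\delta$ on $S'$.
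\end{proof}

The following setting is kept until the end of Section 3. The three manifold $(M,g_0)$ is connected, oriented and noncompact. The domain $\Om\subset M$ is compact, $d$ is the distance to $\Om$, and $\Om^+=\{d\le10\}$ is compact. On $\Om^+\times[0,1]$ we are given a Lorentz metric $-dt^2+g_t$, and $k_t=\frac12\pa_tg_t$ satisfies $|k_t|\le1$. The metric obeys the dominant and strong energy conditions: its Einstein and Ricci tensors satisfy
\begin{equation}\label{EC}
G(X,Y)\ge0,\qquad \Ric(X,X)\ge0\qquad\text{for all future causal }X,Y.
\end{equation}
Since $g_t\ge e^{-2t}g_0$, the function $d$ changes by less than $2$ along any causal curve.

Take the product of this spacetime with a circle, with coordinate $y\in\mathbb R/2\pi\mathbb Z$ and metric $dy^2$. Fix $\tau\in(0,1)$ and consider the four dimensional spacelike hypersurface
\[
V=\{t=T(y)\},\qquad T(y)=\tfrac{\tau}{4}(2+\sin y).
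\]
Its future unit normal is
\begin{equation}\label{normal}
n=\frac{\pa_t+T'\pa_y}{\sqrt{1-T'^2}} .
\end{equation}
Its second fundamental form is bounded by an absolute constant. We write $\theta[f]$ for the expansion of a graph over $V$, and $V_\Om$ for the part of $V$ lying over $\Om$.

\begin{theorem}\label{graph}
Suppose that $\Om^+\times\{1\}$ contains no future outer trapped domain. Suppose also that either $\Om^+\times\{0\}$ contains no past outer trapped domain, or $\tr k_0\le0$ on $\Om^+$. Then there are smooth functions $f_\e$ on $V_\Om$ such that
\[
\theta[f_\e]=-\e f_\e,\qquad \e f_\e\to0\ \text{ uniformly as }\e\to0 .
\]
\end{theorem}

\begin{proof}
Choose a smooth compact domain $S\subset\Om^+$ whose interior contains $\{d\le8\}$. Extend the data that $V$ induces on $S\times S^1$ to a closed manifold. Fix a smooth function $h\ge0$ which vanishes over $\Om$ and is at least $1$ outside $\{d<1\}$. By (J1), solve
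\[
\theta[f]=-(\e+h)f,\qquad f=f_\e .
\]
Lemma \ref{cap} gives a constant $C_1$, independent of $\e$, such that $f\le C_1$ where $3\le d\le7$.

Let $\delta>0$. Lemma \ref{super} gives a function $F$ on the slice $t=1$ with $\theta_{k_1}[F]\ge-\delta$ on $\{d\le5\}$. Regard $F$ as a function, independent of $y$, on the hypersurface $V^+=\{t=1\}$ of the five dimensional spacetime. We compare $f$ with $F$ by a second variation argument of Frankel's type \cite{F}. Consider future causal curves $\gamma$ from a point $p\in V$ to a point $q\in V^+$ with $d(q)\le5$, and maximize
\[
\Phi(\gamma)=f(p)+\operatorname{length}(\gamma)-F(q).
\]
Parametrized by $t$, these curves are uniformly Lipschitz and stay in $\{d\le7\}$. Length is upper semicontinuous, so a maximizer $\gamma$ exists, and it is a geodesic. We claim that its initial point satisfies
\begin{equation}\label{claim}
f(p)\le\max\{C_1,\,2e\delta/\e\}.
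\end{equation}

If $d(q)=5$, then $d(p)\ge3$ and the claim holds. So assume $d(q)<5$. The geodesic is not null. Otherwise a suitable displacement of $q$ by a distance $r$ in $V^+$ would gain length of order $\sqrt r$ while changing $F$ by $O(r)$. Parametrize $\gamma$ by proper time on $[0,l]$. The first variation gives
\[
\gamma'(0)=Wn-\na f,\qquad \gamma'(l)=W^+\pa_t-\na F,\qquad W^+=(1+|\na F|^2)^{1/2}.
\]

Let $E_1,\dots,E_4$ be parallel orthonormal fields perpendicular to $\gamma'$. Choose functions $x_i$ so that $X_i=E_i+x_i\gamma'$ is tangent to $V$ at $p$ and to $V^+$ at $q$. At $p$ we have $df(X_i)=x_i$ and $\<X_i,X_j\>=\delta_{ij}-x_ix_j$. Thus the $X_i$ are orthonormal for the metric of the graph of $f$. The same holds for $F$ at $q$.

Vary $\gamma$ along $X_i$, moving its endpoints along geodesics of $V$ and $V^+$. The acceleration of $p$ is $k(X_i,X_i)n$, and similarly at $q$. The second derivative of $\Phi$ is therefore
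\[
(\na^2f-Wk)(X_i,X_i)\big|_p-(\na^2F-W^+k_1)(X_i,X_i)\big|_q+\int_0^l\<R(E_i,\gamma')\gamma',E_i\> ,
\]
and it is nonpositive. Summing over $i$ gives
\[
-W\theta[f](p)+W^+\theta_{k_1}[F](q)+\int_0^l\Ric(\gamma',\gamma')\le0 .
\]
The projection of $\gamma'$ to the four dimensional spacetime is timelike, so the integral is nonnegative by \eqref{EC}. Hence $W(\e+h)f(p)\le W^+\delta$.

The geodesic equation gives $|t''|\le(t')^2$, so $W^+=t'(l)\le e\,t'(0)$. By \eqref{normal}, $W=-\<\gamma'(0),n\>\ge\frac12t'(0)$. Thus $W^+\le2eW$, which proves \eqref{claim}.

Compare $\gamma$ with the $t$-line through an arbitrary point of $V_\Om$. All lengths are at most $1$, so
\[
\sup_{V_\Om}f\le f(p)+1+\operatorname{osc}F .
\]
The function $F$ does not depend on $\e$. Hence $\limsup_{\e\to0}\sup_{V_\Om}\e f_\e\le2e\delta$, and $\delta$ is arbitrary.

For the lower bound, reverse time, replace $f$ by $-f$, and use the slice $t=0$. We need a function with $\theta_{-k_0}[F]\ge-\delta$ on $\{d\le5\}$. It is given by Lemma \ref{super} if there is no past outer trapped domain, and $F=0$ works if $\tr k_0\le0$. Finally, $h=0$ on $V_\Om$.
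\end{proof}

\section{Second variational formula and spacetime curvature}

Norms of spacetime tensors are taken with respect to $dt^2+g_t$. The curvature operator $\cR$ acts on bivectors by $\<\cR(X\wedge Y),U\wedge U'\>=\<R(X,Y)U',U\>$, and $\varrho$ is its spectral radius. Let $a,\sigma\in(0,1]$ and assume that
\begin{equation}\label{curv}
|\Rm|+|D\Rm|\le a\ \text{ on }\Om\times[0,1],\qquad \varrho\ge\sigma a\ \text{ on }\Om\times\{0\}.
\end{equation}
Parallel transport along the $t$-lines preserves these norms, and the spectral radius is uniformly continuous on bounded sets. We can therefore fix $\tau=\tau(\sigma)$ so that $\varrho\ge\sigma a/2$ on $\Om\times[0,\tau]$. In this section $C$ and $O(\cdot)$ involve only absolute constants.

Take the product with one more line, with coordinate $z$. We get a six dimensional spacetime, with curvature tensor $\bR$ and Einstein tensor $\bG$. Call $\pa_y$ and $\pa_z$ \emph{vertical}, and call a vector \emph{horizontal} if it is orthogonal to both. Let $\pi$ be the horizontal projection. The tensor $\bR$ depends only on the projections of its arguments.

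\begin{lemma}\label{DEC}
$\bG(X,Y)\ge0$ for all future causal $X,Y$.
\end{lemma}

\begin{proof}
Write $\|X\|=(-\<X,X\>)^{1/2}$ for a causal vector. We first show that, in four dimensions,
\begin{equation}\label{GR}
G(X,Y)\ge\tfrac12|R|\,\|X\|\,\|Y\|
\end{equation}
for future causal $X,Y$. Adding a small multiple of $dt^2$ to $G$ preserves \eqref{EC} and makes the dominant energy condition strict. Then $G$ has a timelike eigenvector, by Brouwer's theorem. By continuity, we may thus assume that $G=\operatorname{diag}(\mu,p_1,p_2,p_3)$ in an orthonormal frame, with $|p_i|\le\mu$ and $\mu+\sum p_i\ge0$. Then $R=\mu-\sum p_i$ lies in $[-2\mu,2\mu]$, and
\[
G(X,Y)\ge\mu\big(X^0Y^0-|\vec X||\vec Y|\big)\ge\mu\|X\|\,\|Y\| .
\]
This proves \eqref{GR}. In six dimensions, $\bG(X,Y)=G(\pi X,\pi Y)-\frac12R\<X^v,Y^v\>$. The vertical part $X^v$ of a causal vector satisfies $|X^v|\le\|\pi X\|$, so the lemma follows from \eqref{GR}.
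\end{proof}

Let $f$ solve $\theta[f]=-\e f$ on $V_\Om$, with $|\theta[f]|\le1$. Let $\Si\subset V\times\mathbb R$ be its graph, with induced metric $\gamma$, upward unit normal $\nu$ and null normals $\ell=n+\nu$, $\lb=n-\nu$. Let $k$ be the second fundamental form of $V\times\mathbb R$. For $X$ tangent to $\Si$,
\begin{equation}\label{Dl}
D_X\ell=\chi(X)+\zeta(X)\ell,\qquad \zeta=k(\nu,\cdot).
\end{equation}
Here $\chi$ is the null second fundamental form, with trace $\theta=\theta[f]$. The second fundamental form of $\Si$ in $V\times\mathbb R$ is $\chi-k|_\Si$.

Under a normal variation $\psi\nu$, the derivative of $\theta$ is \cite{AMS}
\[
-\Delta\psi+2\<\zeta,\na\psi\>+\Big(\tfrac12R_\Si-\bG(n,\ell)-\tfrac12|\chi|^2+\dv\zeta-|\zeta|^2-\tfrac12\theta^2+\theta\tr k\Big)\psi .
\]
Take $\psi=\<\pa_z,\nu\>>0$. Translation in $z$ preserves $\theta$, and $\theta=-\e z$ on $\Si$. So this derivative equals $-\<\na z,\na\theta\>=\e|\na z|^2\ge0$. With $Z=\zeta-\na\log\psi$, we obtain the inequality of Schoen and Yau \cite{SY81} in the form
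\begin{equation}\label{stab}
R_\Si+2\dv Z\ge2|Z|^2+|\chi|^2+2\bG(n,\ell)-C|\theta| .
\end{equation}

We now extract curvature from the two squares. Put $\cE=(|\chi|^2+|Z|^2)^{1/2}$. For an orthonormal frame $e_i$ of $\Si$, define tensors on $\Si$ by
\begin{gather*}
P_1(X,Y)=\sum_i\<\bR(e_i,X)Y,e_i\>,\qquad P_2(X,Y,U)=\<\bR(X,Y)\ell,U\>,\\
P_3(X,Y)=-\<\bR(X,Y)\ell,n\> .
\end{gather*}
The derivatives of $n$ and $\nu$ along $\Si$ are $O(1+|\chi|)$. Hence \eqref{curv} gives
\begin{equation}\label{Pb}
|P_j|\le Ca,\qquad |\na P_j|\le Ca(1+\cE).
\end{equation}
In the Gauss equation, the terms quadratic in $k$ cancel. So
\begin{equation}\label{gauss}
\Ric_\Si=P_1+O(\cE+\cE^2).
\end{equation}
Differentiating \eqref{Dl} gives
\begin{align*}
P_2(X,Y,U)&=(\na_X\chi)(Y,U)-(\na_Y\chi)(X,U)+\zeta(Y)\chi(X,U)-\zeta(X)\chi(Y,U),\\
P_3(X,Y)&=d\zeta(X,Y)+k(X,\chi Y)-k(Y,\chi X).
\end{align*}
Note that $d\zeta=dZ$. Pair the first equation with $P_2$ and the second with $P_3$, and move the derivatives off $\chi$ and $Z$. By \eqref{Pb}, the vector field $Y_1^i=2P_2^{ijk}\chi_{jk}+2P_3^{ij}Z_j$ satisfies
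\begin{equation}\label{codazzi}
\dv Y_1=|P_2|^2+|P_3|^2+O\big(a(\cE+\cE^2)\big),\qquad |Y_1|\le Ca\cE .
\end{equation}

The quantity that we shall gain is
\[
Q=|P_1|^2+|P_2|^2+|P_3|^2+a\,\bG(n,\ell)\ \ge0 .
\]
The next lemma is the reason for introducing the circle. It is pointwise linear algebra, valid for any algebraic curvature tensor satisfying \eqref{EC}.

\begin{lemma}\label{alg}
If $Q=0$ at a point where $\pa_y$ is not tangent to $\Si$, then $\varrho=0$ there.
\end{lemma}

\begin{proof}
Let $\Pi$ be the tangent space of $\Si$. By Lemma \ref{DEC}, the vector dual to $\bG(\ell,\cdot)$ is causal or zero. It is orthogonal to $n$, so it vanishes. For unit vectors $e,e'\in\Pi$ and real $s,s'$, apply Lemma \ref{DEC} to the null vectors $\lb+2se+s^2\ell$ and $\lb+2s'e'+s'^2\ell$. We get
\[
\bG(\lb+2se,\ \lb+2s'e')\ge0\qquad\text{for all }s,s' .
\]
Hence $\bG(e,e')=\bG(e,\lb)=0$. So $\bG$ is a multiple $m\,\ell\otimes\ell$, and being trace free it equals the Ricci tensor. The Ricci tensor vanishes on vertical vectors. Thus $m=0$ unless $\ell$ is horizontal.

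From $P_2=P_3=0$ we get
\begin{equation}\label{A}
\bR(X,Y)\ell=0\qquad(X,Y\in\Pi).
\end{equation}
Consider the bilinear form $\<\bR(\lb,X)Y,\ell\>$ on $\Pi$. Its symmetric part is $P_1$, because the Ricci tensor vanishes on $\Pi$. Its skew part vanishes by \eqref{A} and the first Bianchi identity. So the form is zero. Since $\lb^\perp=\Pi+\mathbb R\lb$, this and \eqref{A} give
\begin{equation}\label{B}
\<\bR(U,X)Y,\ell\>=0\qquad(X,Y\in\Pi,\ U\in\lb^\perp).
\end{equation}

Put $\mathcal H=\pi(\Pi)$ and $L=\pi(\ell)$. Since $\pa_y\notin\Pi$, we have $\dim\mathcal H\ge3$. The vector $L$ is null if $\ell$ is horizontal, and timelike otherwise. From now on bivectors, Hodge duals and orthogonal complements refer to four dimensions. The Weyl operator commutes with $*$. We claim that there is a null vector $v$ such that $\Ric$ is a multiple of $v\otimes v$ and the Weyl operator annihilates $\mathcal N=v\wedge v^\perp$.

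Suppose first that $\lb$ is not horizontal. Then $\pi U$ is arbitrary in \eqref{B}. Since $\dim\mathcal H\ge3$, the bivectors $\pi U\wedge\pi X$ span all bivectors. Therefore $\cR(L\wedge\mathcal H)=0$.
\begin{itemize}
\item If $L$ is timelike, then $m=0$. The kernel of $\cR$ contains $e_0\wedge e_1$ and $e_0\wedge e_2$ for some orthonormal frame with $e_0$ parallel to $L$. It also contains their duals, so it contains $\mathcal N$ for $v=e_0+e_3$.
\item If $L$ is null, then $\mathcal H=L^\perp$, and we take $v=L$. The Ricci part of $\cR$ is a multiple of $\Theta\mapsto v\wedge\iota_v\Theta$. It annihilates $\mathcal N$, so the Weyl part does too.
\end{itemize}

Suppose next that $\lb$ is horizontal, and take $v=\lb$. Then $\mathcal H=v^\perp$. Since $\pa_y\notin\Pi$, the vector $\ell$ is not horizontal, so $L$ is timelike and $m=0$. If $\Theta\in\mathcal N$, then both $\Theta$ and $*\Theta$ lie in $\Lambda^2\mathcal H$. By \eqref{A}, both $\cR\Theta$ and $*\cR\Theta$ have zero contraction with $L$. As $L$ is timelike, $\cR\Theta=0$. This proves the claim.

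Use $*$ to regard $\Lambda^2$ as $\mathbb C^3$. Then $\mathcal N\subset\mathcal N^\perp\subset\Lambda^2$ is a complete complex flag, and the Weyl operator is complex linear, self-adjoint and trace free. It annihilates $\mathcal N$, so it maps $\Lambda^2$ into $\mathcal N^\perp$. Having zero trace, it then maps $\mathcal N^\perp$ into $\mathcal N$. The Ricci part maps $\Lambda^2$ into $\mathcal N$ and annihilates $\mathcal N^\perp$. Hence $\cR^3=0$.
\end{proof}

By \eqref{normal}, $\pa_y$ can be tangent to $\Si$ only where $\cos y=0$. We treat these points by adding one more divergence. Since $D^2y=0$ and the mean curvature vector of $\Si$ is bounded, we have $|\Delta y|\le C_0$ for an absolute constant $C_0$. Put $\beta(y)=-\frac12\sin2y$. Then
\[
\dv(\beta\na y)\ge B:=\beta'(y)|\na y|^2-C_0|\beta(y)| .
\]

Both $a^{-2}Q$ and $B$ are continuous functions of three variables: the four dimensional curvature tensor divided by $a$, the angle $y$, and the unit vector $\nu\perp n$. Let the first variable range over all algebraic curvature tensors which have norm at most $1$, satisfy \eqref{EC}, and have spectral radius at least $\sigma/2$. The three variables then range over a compact set that depends only on $\sigma$. By Lemma \ref{alg}, at every zero of $Q$ in this set we have $\cos y=0$ and $|\na y|=1$, so $B=1$. Thus $a^{-2}Q$ has a positive lower bound where $B\le\frac12$. Since $B$ is bounded, there are $\omega,c\in(0,1]$, depending only on $\sigma$, with $a^{-2}Q+\omega B\ge c$. So $Y_2=\omega a^2\beta\na y$ satisfies
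\begin{equation}\label{gain}
Q+\dv Y_2\ge ca^2,\qquad |Y_2|\le Ca .
\end{equation}

It remains to make use of $P_1$. We deform the metric in the direction of its Ricci curvature, as in \cite{KW}, but with $P_1$ in place of $\Ric_\Si$. For small $\eta>0$ define $\hat\gamma$ by
\[
\hat\gamma^{ij}=\gamma^{ij}+\eta P_1^{ij}.
\]
Then $\frac12\gamma\le\hat\gamma\le2\gamma$. By \eqref{Pb}, the difference $\Gamma$ of the two connections satisfies $|\Gamma|\le C\eta a(1+\cE)$. Write $O_*$ for any term bounded by $C\big(\eta a(\cE+\cE^2)+\eta^2a^2\big)$. The formula for the change of the Ricci tensor gives
\[
\hat R=\hat\gamma^{ij}(\Ric_\Si)_{ij}+\dv Y_0+O(|\Gamma|^2),\qquad Y_0^k=\hat\gamma^{ij}\Gamma^k_{ij}-\hat\gamma^{kj}\Gamma^i_{ij}.
\]
By \eqref{gauss} this becomes
\begin{equation}\label{Rhat}
\hat R=R_\Si+\eta|P_1|^2+\dv Y_0+O_* .
\end{equation}

Put $\hat Z=Z+\frac12(-Y_0+\eta Y_1+\eta Y_2)$. Then $|\hat Z-Z|\le C\eta a(1+\cE)$, so
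\[
\dv_{\hat\gamma}\hat Z=\dv\hat Z+O_*,\qquad |\hat Z|^2_{\hat\gamma}=|Z|^2+O_* .
\]
Combine \eqref{stab}, \eqref{codazzi} and \eqref{Rhat}, and use $2\bG(n,\ell)\ge\eta a\,\bG(n,\ell)$. We find
\[
\hat R+2\dv_{\hat\gamma}\hat Z-\tfrac32|\hat Z|^2_{\hat\gamma}\ \ge\ \tfrac12\cE^2+\eta(Q+\dv Y_2)+O_*-C|\theta| .
\]
For small $\eta$ we have $|O_*|\le\frac12\cE^2+C\eta^2a^2$. By \eqref{gain}, the right side is then at least $(c\eta-C\eta^2)a^2-C|\theta|$. Fixing $\eta$ small in terms of $\sigma$ proves the following.

\begin{theorem}\label{psc}
For every $\sigma\in(0,1]$ there are $c_1,c_2\in(0,1]$ with this property. Assume \eqref{curv}, and let $f$ solve $\theta[f]=-\e f$ on $V_\Om$ with $|\theta[f]|\le c_2a^2$. Then the graph of $f$ carries a metric $\hat\gamma\ge\frac12\gamma$ and a vector field $\hat Z$ such that
\[
\hat R+2\dv_{\hat\gamma}\hat Z-\tfrac32|\hat Z|^2_{\hat\gamma}\ge c_1a^2 .
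\]
\end{theorem}

\section{Radius of regions with a lower bound on scalar curvature}

Let $\Om$ be a compact domain in an oriented Riemannian three manifold, and let $\Gamma\subset\Om$ be a smooth simple closed curve that is homologous to zero in $\Om$. Consider the numbers $r$ for which the closure of the $r$-neighborhood $N_r(\Gamma)$ lies in the interior of $\Om$, and $\Gamma$ is nonzero in $H_1(N_r(\Gamma);\mathbb R)$. Let $\Rad(\Om)$ be the supremum of these $r$ over all $\Gamma$. This is the homological form of the radius in \cite{SY83}. For a Euclidean ball, it is at least half the usual radius.

We use Gromov's band inequality \cite{G}. Let $X$ be a compact oriented Riemannian manifold of dimension $m\le7$ with scalar curvature at least $\Lambda>0$. Suppose that $X$ has a map of nonzero degree to $T^{m-1}\times[-1,1]$ which sends boundary to boundary. Then the preimages of the two ends are at distance at most $2\pi\sqrt{(m-1)/(m\Lambda)}$. The passage from curves to bands below follows \cite{HKKZ}.

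\begin{theorem}\label{radius}
Suppose that $\Om\times S^1$ has a metric and a vector field $Z$ with
\[
R+2\dv Z-\tfrac32|Z|^2\ge\Lambda>0,
\]
and that the projection to $\Om$ is $\kappa$-Lipschitz. Then $\Rad(\Om)\le2\pi\kappa/\sqrt\Lambda$.
\end{theorem}

\begin{proof}
Multiply the inequality by $\varphi^2$, where $\varphi$ has compact support in the interior, and integrate by parts. This gives
\[
\int\tfrac83|\na\varphi|^2+R\varphi^2\ge\Lambda\int\varphi^2 .
\]
Let $\Gamma$ and $r$ be as in the definition of the radius, and let $r'<r$. Choose a connected smooth compact domain $B_1$ with $N_{r'}(\Gamma)\subset B_1\subset N_r(\Gamma)$. The first Dirichlet eigenfunction $u$ of $-\frac83\Delta+R$ on a slightly larger domain is positive on $B_1\times S^1$ and satisfies $-\frac83\Delta u+Ru\ge\Lambda u$. Add $u^{4/3}(d\phi_1^2+d\phi_2^2)$ to the metric. The resulting metric on $B_1\times S^1\times T^2$ has scalar curvature
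\[
R-\tfrac83u^{-1}\Delta u\ge\Lambda .
\]

Let $B_0$ be a thin tube about $\Gamma$, and let $B=B_1\setminus\operatorname{int}B_0$. There is a class in $H^1(B_1;\mathbb Z)$ which is nonzero on $\Gamma$. It vanishes on a meridian of $B_0$. Intersection with a chain bounded by $\Gamma$ gives a class in $H^1(B;\mathbb Z)$ which is $\pm1$ on that meridian. These two classes define a map $B\to T^2$ whose restriction to $\pa B_0$ has nonzero degree.

Hence $B\times S^1\times T^2$ has a map of nonzero degree to $T^5\times[-1,1]$, with the two ends corresponding to $\pa B_0$ and $\pa B_1$. Gromov's inequality gives $\operatorname{dist}(\pa B_0,\pa B_1)\le2\pi\kappa/\sqrt\Lambda$. Let $B_0$ shrink to $\Gamma$ and let $r'\to r$.
\end{proof}

\section{Existence of black holes}

Suppose that the hypotheses of Theorem \ref{graph} hold together with \eqref{curv}. For small $\e$, the function $f_\e$ satisfies the hypothesis of Theorem \ref{psc}. Its graph is diffeomorphic to $\Om\times S^1$. The metric $\hat\gamma$ dominates $\frac12e^{-2}g_0$, so the projection to $\Om$ is $4$-Lipschitz. Theorem \ref{radius} now gives
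\[
\Rad(\Om)\le\frac{8\pi}{\sqrt{c_1}\;a}.
\]
So if the radius is larger than this, the hypotheses of Theorem \ref{graph} must fail. Rescale lengths by $\lambda$, and put $a=A\lambda^2$ and $C(\sigma)=9\pi/\sqrt{c_1}$. We have proved the main theorem.

\begin{theorem}\label{main}
For every $\sigma\in(0,1]$ there is a constant $C(\sigma)$ with the following property. Let $M$ be a connected, oriented, noncompact spacelike hypersurface in a four dimensional spacetime, and let $\Om\subset M$ be a compact domain. Let $A,\lambda>0$ satisfy $A\lambda^2\le1$, and suppose that the closed $10\lambda$-neighborhood $\Om^+$ of $\Om$ in $M$ is compact.

Assume that the metric has the Gaussian form $-dt^2+g_t$ on $\Om^+\times[0,\lambda]$. Assume that there it obeys the dominant and strong energy conditions (for instance, it is vacuum) and the bounds
\[
|k_t|\le\lambda^{-1},\qquad |\Rm|+\lambda|D\Rm|\le A .
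\]
If
\[
\varrho\ge\sigma A\ \text{ on }\Om\qquad\text{and}\qquad \Rad(\Om)\ge\frac{C(\sigma)}{A\lambda},
\]
then $\Om^+\times\{\lambda\}$ contains a future outer trapped domain, or $\Om^+\times\{0\}$ contains a past outer trapped domain. If in addition $\tr k_0\le0$ on $\Om^+$, then the first alternative holds.
\end{theorem}

The condition on $\varrho$ holds whenever the Kretschmann scalar satisfies $|R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}|\ge24\sigma^2A^2$. In vacuum, $\varrho$ is the spectral radius of $E+iB$, where $E$ and $B$ are the electric and magnetic parts of the Weyl tensor. It can therefore be read off from the initial data. It vanishes exactly for Petrov types III, N and O. Spacetimes all of whose curvature invariants vanish contain no closed trapped surfaces \cite{S}.

\begin{corollary}
Assume the hypotheses of Theorem \ref{main}. Assume also that $\tr k_0\le0$ on $\Om^+$, or that $\Om^+\times\{0\}$ contains no past outer trapped domain.
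\begin{enumerate}
\item[(a)] Every compact spacelike hypersurface which contains $\Om^+\times\{\lambda\}$ in its interior, and whose boundary is nonempty and satisfies $H+\tr_\pa k>0$, contains an apparent horizon.
\item[(b)] If the spacetime obeys the null energy condition and has a connected noncompact Cauchy hypersurface, then it is future null geodesically incomplete.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $K$ be the future outer trapped domain. By \cite{AM,E}, a marginally outer trapped surface lies between an inner boundary with $H+\tr k<0$ and an outer boundary with $H+\tr k>0$. This gives (a). For (b) we use Penrose's argument \cite{P}. If all outgoing null normal geodesics of $\pa K$ were future complete, they would focus within bounded affine length. Then $\pa J^+(K)$ would be compact, which is impossible when the Cauchy hypersurface is connected and noncompact.
\end{proof}

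We finally show that the order $1/(A\lambda)$ is optimal, even in vacuum. On $\mathbb R^3$ put
\[
\vartheta^1=\cos x_3\,dx_1+\sin x_3\,dx_2,\qquad \vartheta^2=-\sin x_3\,dx_1+\cos x_3\,dx_2,
\]
and, for small $\alpha>0$,
\[
g_0=e^{2\alpha}(\vartheta^1)^2+e^{-2\alpha}(\vartheta^2)^2+dx_3^2,\qquad k_0=-\frac{\sinh2\alpha}{\sqrt3}\,g_0 .
\]
These data describe a homogeneous standing gravitational wave, of Bianchi type VII$_0$. The Ricci eigenvalues of $g_0$ are $\pm\sinh4\alpha$ and $-2\sinh^22\alpha$, so the vacuum constraints hold. We have $B=0$, and $E$ has eigenvalues $\pm4\alpha+O(\alpha^2)$ and $O(\alpha^2)$.

The Einstein equations reduce to ordinary differential equations. Their solution depends smoothly on $\alpha$ and is constant when $\alpha=0$. Hence for $0\le t\le1$ the metric differs from the Minkowski metric by $O(\alpha)$ in $C^3$, uniformly on $\mathbb R^3$. So the curvature hypotheses of Theorem \ref{main} hold everywhere, with $\lambda=1$, with $A$ a fixed multiple of $\alpha$, and with a fixed $\sigma$. Also $\tr k_0<0$.

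In the slice $t=1$, the coordinate sphere of radius $r$ has expansion $(2+O(\alpha))/r+O(\alpha)$. This is positive for $r\le c/\alpha$, where $c>0$ is an absolute constant. By the maximum principle, the ball of radius $c/\alpha$ contains no future outer trapped domain. Yet it contains $\Om^+$ for a domain $\Om$ whose radius is of order $1/\alpha$. Thus $C(\sigma)/(A\lambda)$ cannot be replaced by any quantity of smaller order as $A\lambda^2\to0$. On a ball of radius a large multiple of $1/\alpha$, the theorem applies to these solutions and to all nearby vacuum solutions, with or without symmetry.

\begin{remark}
{\em
As in \cite{SY83,Y}, the lower bound on the source is pointwise, and we do not claim that the initial slice is free of trapped surfaces. In that respect the theorem differs from the formation results of \cite{C,KLR,AL}. The constant $C(\sigma)$ comes from a finite dimensional minimization, and we have not computed it. For matter with $\mu-|J|$ of order $A$, the threshold $A^{-1/2}$ of \cite{SY83} is the better one. Theorem \ref{main} applies when $\mu-|J|$ vanishes on part or all of the region.
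}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} X. An and J. Luk, \emph{Trapped surfaces in vacuum arising dynamically from mild incoming radiation}, Adv. Theor. Math. Phys. 21 (2017).

\bibitem{AEM} L. Andersson, M. Eichmair and J. Metzger, \emph{Jang's equation and its applications to marginally trapped surfaces}, Contemp. Math. 554 (2011).

\bibitem{AMS} L. Andersson, M. Mars and W. Simon, \emph{Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes}, Adv. Theor. Math. Phys. 12 (2008).

\bibitem{AM} L. Andersson and J. Metzger, \emph{The area of horizons and the trapped region}, Comm. Math. Phys. 290 (2009).

\bibitem{BOM} R. Beig and N. \'O Murchadha, \emph{Trapped surfaces due to concentration of gravitational radiation}, Phys. Rev. Lett. 66 (1991).

\bibitem{BF} H. Bray and F. Finster, \emph{Curvature estimates and the positive mass theorem}, Comm. Anal. Geom. 10 (2002).

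\bibitem{Ca} A. Carlotto, \emph{Rigidity of stable marginally outer trapped surfaces in initial data sets}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{C} D. Christodoulou, \emph{The Formation of Black Holes in General Relativity}, European Mathematical Society, 2009.

\bibitem{CF} P. Concus and R. Finn, \emph{On capillary free surfaces in a gravitational field}, Acta Math. 132 (1974).

\bibitem{DMY} D. Dey, P. Mondal and S.-T. Yau, \emph{Boundary-geometry-driven black hole formation in vacuum}, arXiv:2609.02311.

\bibitem{E} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).

\bibitem{F} T. Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. 11 (1961).

\bibitem{G} M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018).

\bibitem{HKKZ} S. Hirsch, D. Kazaras, M. Khuri and Y. Zhang, \emph{Spectral torical band inequalities and generalizations of the Schoen--Yau black hole existence theorem}, arXiv:2301.08270.

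\bibitem{I} R. Isaacson, \emph{Gravitational radiation in the limit of high frequency. II}, Phys. Rev. 166 (1968).

\bibitem{KW} J. Kazdan and F. Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27, Part 2 (1975).

\bibitem{KLR} S. Klainerman, J. Luk and I. Rodnianski, \emph{A fully anisotropic mechanism for formation of trapped surfaces in vacuum}, Invent. Math. 198 (2014).

\bibitem{P} R. Penrose, \emph{Gravitational collapse and space-time singularities}, Phys. Rev. Lett. 14 (1965).

\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem{SY83} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983).

\bibitem{S} J. M. M. Senovilla, \emph{On the existence of horizons in spacetimes with vanishing curvature invariants}, J. High Energy Phys. 11 (2003), 046.

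\bibitem{Y} S.-T. Yau, \emph{Geometry of three manifolds and existence of black hole due to boundary effect}, Adv. Theor. Math. Phys. 5 (2001).

\end{thebibliography}
\end{document}
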